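\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\de}{\partial}
\newcommand{\db}{\bar{\partial}}
\newcommand{\ddbar}{i\partial\bar{\partial}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\title[Complete Calabi-Yau metrics]{On complete Calabi-Yau metrics in the complement of a normal crossings divisor}
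\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct complete Ricci-flat K\"ahler metrics on the complement of a simple normal crossings anticanonical divisor in a Fano $n$-fold, whenever its components are proportional and their number $k$ is less than $n$. This answers a question of Yau and Tian-Yau for these pairs, extending the cases $k=1$ of Tian-Yau and $k=2$ of Collins-Li. The metrics come in a $k(k-1)/2$-parameter family, and their tangent cone at infinity is a $k$-dimensional Euclidean half-space.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we study the existence and the geometry at infinity of complete Calabi-Yau metrics on complements of reducible anticanonical divisors. We begin with the setup and the open problem, and then recall the idea from the collapsing theory of the K\"ahler-Ricci flow that guides our approach.

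\subsection{The Tian-Yau problem}\label{setup}
Let $X^n$ be a Fano manifold, $n\geq 2$, and let $D=D_1+\dots+D_k\in|-K_X|$ be a simple normal crossings divisor. The affine variety $U=X\backslash D$ has a holomorphic volume form $\Omega$ with simple poles along $D$, and we put $\mu=i^{n^2}\Omega\wedge\ov{\Omega}$. The following question goes back to Yau \cite{Ya2} and Tian-Yau \cite{TY}, see also \cite{CL,CTY}:

\begin{quest}\label{q}
Does $U$ carry a complete K\"ahler metric $\omega$ with $\omega^n=\mu$?
\end{quest}

Such a metric is Ricci-flat. We say that the components of $D$ are \emph{proportional} if $D_j\in|d_jL|$ for one ample line bundle $L$ and integers $d_j>0$. This is automatic when $X$ has Picard number $1$.

Tian-Yau \cite{TY} answered Question \ref{q} for $k=1$, and Collins-Li \cite{CL} for two proportional components and $n\geq 3$. For more proportional components, Collins-Tong-Yau \cite{CTY} solved the real Monge-Amp\`ere equation which governs a homogeneous ansatz near $D_1\cap\dots\cap D_k$. To turn an ansatz into a metric by gluing, one also needs models near all the other strata of $D$. As far as we know, the existence problem has remained open for $3\leq k<n$, even when $X=\mathbb{P}^n$.

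\subsection{Distances across a bad region}\label{idea}
A similar difficulty appears for collapsing K\"ahler-Ricci flows, where there is no model for the metric near the singular fibers. Li-Tosatti \cite{LT} showed how to compute distances in spite of this. The bad region has small volume, so by Jacobian monotonicity a typical geodesic spends little time in it. An auxiliary function with a one-sided Laplacian bound, in their case Perelman's reduced distance, is then smeared over small balls to obtain an estimate between given points. This strategy was developed further in \cite{LTZ}, and a static precursor appears in \cite{LT2}.

We apply this idea at infinity in $U$. The bad region will contain the ends of $U$ along all strata of $D$ but the deepest, and we never model the Calabi-Yau metric there.

\subsection{Our results}\label{results}
From now on we assume that the components of $D$ are proportional and that $k<n$. Put
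$$q=n-k,\qquad \gamma=\frac{q+2}{q+1},\qquad a=\frac{2}{\gamma}-1=\frac{q}{q+2}.$$
Every intersection of components of $D$ is smooth and connected, and $Y=D_1\cap\dots\cap D_k$ is a Calabi-Yau $q$-fold. By Yau's Theorem \cite{Ya} and the extension of K\"ahler potentials from submanifolds \cite[Proposition 2.1]{CGZ}, there is a Hermitian metric on $L$ whose curvature $\theta$ is a K\"ahler form on $X$ with $\theta_Y=\theta|_Y$ Ricci-flat. Choose defining sections $\sigma_j$ of $D_j$, scaled so that
$$\rho_j:=-\frac{1}{d_j}\log|\sigma_j|^2\geq 1.$$
Then $\ddbar\rho_j=\theta$ on $U$, so the differences $\rho_j-\rho_k$ are pluriharmonic. Fix any $A\in GL_{k-1}(\R)$, write $\rho=\rho_k$, and define
$$x=A(\rho_1-\rho,\dots,\rho_{k-1}-\rho),\qquad y=c\rho^{\gamma/2},\qquad \Phi=|x|^2+\frac{q+2}{2}y^2,$$
where the constant $c>0$ is fixed in Lemma \ref{generic}. The function $\Phi$ is a strictly psh exhaustion of $U$, bounded away from zero. Our first result, proved in section \ref{sectexist}, is:

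\begin{thm}\label{main}
Suppose that the components of $D$ are proportional and $k<n$. For every $A$ there is $\vp\in C^\infty(U)$ such that $\omega=\ddbar\vp$ is a complete K\"ahler metric with $\omega^n=\mu$, and
\begin{equation}\label{growth}
|\vp-\Phi|\leq C\Phi^{1-\kappa/2},
\end{equation}
where $\kappa>0$ depends only on $n$ and $k$.
\end{thm}

The index of $X$ is at least $k$. By Kobayashi-Ochiai \cite{KO} it is at most $n+1$, and it equals $n+1$ or $n$ only for $\mathbb{P}^n$ or a quadric respectively. The complement of $n+1$ general hyperplanes in $\mathbb{P}^n$ is flat, so we obtain:

\begin{cor}\label{picard}
Question \ref{q} has a positive answer whenever $X$ has Picard number $1$, except possibly in two cases: $X=\mathbb{P}^n$ and $D$ is the union of a quadric and $n-1$ hyperplanes, or $X$ is a quadric and $D$ is the union of $n$ hyperplane sections.
\end{cor}

Our second result, proved in section \ref{sectcone}, describes the distance function $d$ of $\omega$. Let
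$$\Pi=(x,y):U\to\HH:=\R^{k-1}\times[0,\infty),\qquad S_r=\{\Phi<r^2\}.$$

\begin{thm}\label{cone}
The metrics of Theorem \ref{main} satisfy
$$\sup_{P,P'\in S_r}\big|d(P,P')-|\Pi(P)-\Pi(P')|\big|=o(r)\quad\text{as }r\to\infty.$$
In particular, the tangent cone at infinity is unique and isometric to the Euclidean half-space $\HH$, its renormalized limit measure is a multiple of $y^a\,dx\,dy$, and the volume of geodesic balls of radius $r$ is asymptotic to a positive multiple of $r^{k+a}$.
\end{thm}

It follows that different inner products $A^TA$ give different K\"ahler metrics. For $k=1$ we recover the volume growth $r^{2n/(n+1)}$ of \cite{TY}. For $k=2$ the growth is $r^{3-2/n}$, slower than the growth $r^{4n/(n+2)}$ in \cite{CL}, so our metrics differ from those of Collins-Li.

The potential $\Phi$ is not the homogeneous ansatz of \cite{CL,CTY}. The invertible functions on $U$ give a map to $(\C^*)^{k-1}$, and $\Phi$ is a flat potential on the base plus the Tian-Yau potential on the fibers. Flat factors play a similar role in the metrics on $\C^n$ of \cite{Li,CR,Sz}. The advantage of this choice is that the part of $S_r$ where $\ddbar\Phi$ is far from Calabi-Yau has relative volume $O(r^{-a})$, which is the situation of section \ref{idea}.

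To make use of this we first need the potential estimate \eqref{growth}, and here the tools are different from those of \cite{LT}. In section \ref{sectmax} we prove a scale-invariant maximum principle that sees the bad region only through its volume, using an auxiliary Monge-Amp\`ere equation as in Guo-Phong-Tong \cite{GPT}. We then iterate from large scales to small ones, in the manner of Caffarelli \cite{Ca}, Savin \cite{Sa} and Sz\'ekelyhidi \cite{Sz2}. Completeness follows from a smearing argument, and Theorem \ref{cone} from the whole scheme of \cite{LT}, with a difference of K\"ahler potentials in place of the reduced distance.

Throughout, the Riemannian metric $g$ of a K\"ahler form $\omega$ is normalized by $\Delta_g=2\tr_\omega\ddbar$. The \emph{density} of a psh function $u$ is $(\ddbar u)^n/\mu$. Constants $C$ may depend on $X,D,A$ and the choices above, but not on the large parameters $r,R$.

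\section{The model metric}\label{sectmodel}
Let $\omega_0=\ddbar\Phi$, with Riemannian metric $g_0$ and density $F=\omega_0^n/\mu$. Since $\gamma/(\gamma-1)=q+2$, a direct computation gives
\begin{equation}\label{model}
\omega_0=2\sum_j i\de x_j\wedge\db x_j+2i\de y\wedge\db y+c'\rho^{\gamma-1}\theta,\qquad c'=\frac{(q+2)\gamma c^2}{2},
\end{equation}
where the last two terms add up to $\frac{q+2}{2}\ddbar y^2$. In particular $\Pi$ is $1$-Lipschitz with respect to $g_0$ on all of $U$.

\subsection{The generic region}
Let $G=\{\rho>K(1+|x|)\}$, with $K$ a large constant. On $G$ we have $\rho_j\geq\rho/2$ for all $j$, so $G$ lies in a small neighborhood of $Y$.

\begin{lem}\label{generic}
For a suitable $c>0$ and $K$ large, the following hold on $G$.
\begin{enumerate}
\item $F=1+O(e^{-\rho/5})$.
\item $\Pi_*(\mu|_G)=(1+O(e^{-\rho/5}))\mm$ on $\Pi(G)$, where $\mm=c_0y^a\,dx\,dy$ and $c_0>0$.
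\item $G$ is covered by finitely many coordinate systems $(x,y,\vartheta,w)$, where $\vartheta$ ranges over a $k$-torus and $w$ over a ball in $Y$. In each of them $\mu$ is comparable to $\mm\,d\vartheta\,dw$, the fields $\de_{x_j},\de_y$ are $g_0$-orthonormal up to $O(e^{-\rho/5})$, and the other coordinate fields have length $O(y^{1/(q+2)})$.
\end{enumerate}
\end{lem}
\begin{proof}
Near a point of $Y$ choose a holomorphic frame of $L$, of squared norm $e^{-\phi}$, and coordinates $(z_1,\dots,z_k,w)$ in which $\sigma_j=z_j$. Then $\rho_j=\phi-d_j^{-1}\log|z_j|^2$, and $|z|\leq Ce^{-\rho/4}$ on $G$. The forms $\de\rho_1,\dots,\de\rho_k,dw$ are a frame of the logarithmic cotangent bundle, and in this frame $dz_j=O(|z|)$ and $\theta=\theta_Y(w)+O(|z|)$.

Let $\omega_0'$ be the form \eqref{model} with $\theta$ replaced by $\theta_Y(w)$. Its eigenvalues in this frame are at least $C^{-1}\rho^{\gamma-2}$, so
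\begin{equation}\label{close}
\omega_0=(1+O(\rho|z|))\,\omega_0'=(1+O(e^{-\rho/5}))\,\omega_0'.
\end{equation}
Since $\gamma-2+q(\gamma-1)=0$, the form $(\omega_0')^n$ is a fixed multiple of
$$c^{2(q+1)}\bigwedge_j (i\de\rho_j\wedge\db\rho_j)\wedge\theta_Y^q.$$
The residue of $\Omega$ along $Y$ is a holomorphic volume form and $\theta_Y$ is Ricci-flat. Hence $\mu$ is also a constant multiple of this form, up to a factor $1+O(|z|)$, with a constant independent of the chart. This determines $c$ and proves (1).

For $|z|$ small we can use $\rho_j$, $\vartheta_j=\arg z_j$ and $w$ as coordinates, and up to a constant and a factor $1+O(|z|)$ we have $\mu=d\rho_1\cdots d\rho_k\,d\vartheta\,\theta_Y^q$. Since $d\rho_1\cdots d\rho_k$ is a multiple of $y^a\,dx\,dy$, (2) follows using a partition of unity near $Y$.

On the fields $\de_{\rho_l}$ the forms $dw$ vanish and $\mathrm{Im}\,\de\rho_j=O(|z|)$, so \eqref{close} shows that $\de_{x_j},\de_y$ are almost orthonormal. The remaining coordinate fields have bounded components in our frame, so their length is $O(\rho^{(\gamma-1)/2})=O(y^{1/(q+2)})$.
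\end{proof}

\subsection{The bad region}
Consider the Hermitian metric
$$\omega_{\log}=\theta+\sum_j i\de\rho_j\wedge\db\rho_j.$$
In coordinates on $X$ in which $D=\{z_1\cdots z_l=0\}$, it is uniformly equivalent to the flat metric in the variables $(\log z_1,\dots,\log z_l,z_{l+1},\dots,z_n)$. In particular $\omega_{\log}^n$ is comparable to $\mu$.

\begin{lem}\label{bad}
We have $F\leq C\rho^n$ on $U$, and for $r\geq1$,
$$\int_{S_r\backslash G}(\mu+\omega_0^n)\leq Cr^k.$$
\end{lem}
\begin{proof}
The first bound holds because $\omega_0\leq C\rho\,\omega_{\log}$. The set $S_r\backslash G$ is contained in $B=\{\max_j\rho_j\leq Cr\}$. Each factor $\omega_{\log}$ contributes at most one pole $|z_j|^{-2}$, so
$$\int_B\omega_{\log}^m\wedge\theta^{n-m}\leq Cr^{\min(m,k)},$$
and the case $m=n$ bounds $\mu(B)$. Now expand $\omega_0^n$ using \eqref{model}. A nonzero term has $j\leq k-1$ factors from the first summand and $e\leq 1$ from the second, and is bounded by
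$$C\rho^{(\gamma-1)(n-j)-e}\,\omega_{\log}^{j+e}\wedge\theta^{n-j-e}.$$
The exponent of $\rho$ is nonnegative since $n-j\geq q+1$. The integral over $B$ is thus at most $Cr^{j+(\gamma-1)(n-j)}$. This exponent increases with $j$, and equals $k$ when $j=k-1$.
\end{proof}

\subsection{Rescaling}
Put
$$\Pi_r=\frac{\Pi}{r},\quad \mu_r=\frac{\mu}{r^{k+a}},\quad\nu_r=F\mu_r,\quad \Sigma_s=\Big\{|x|^2+\frac{q+2}{2}y^2<s^2\Big\}\subset\HH,$$
so that $S_{sr}=\Pi_r^{-1}(\Sigma_s)$. By Lemmas \ref{generic} and \ref{bad}, $(\Pi_r)_*\mu_r\to\mm$ in total variation on each $\Sigma_s$ as $r\to\infty$, and
\begin{equation}\label{L1}
\int_{S_r}|F-1|\,d\mu_r\leq Cr^{-a}.
\end{equation}
We fix once and for all
$$p=n+\frac a4,\qquad\delta=\frac{a}{4p},\qquad\kappa=\frac{\delta}{4}.$$
On $S_r$ we have $|F^{1/n}-1|^n\leq|F-1|$ and $|F^{1/n}-1|\leq Cr^2$, so \eqref{L1} gives
\begin{equation}\label{Lp}
\|F^{1/n}-1\|_{L^p(S_r,\mu_r)}\leq Cr^{-2\delta}.
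\end{equation}

Call a function on an open subset of $\HH$ \emph{admissible} if it is a smooth function of $(x,y^2)$, up to $y=0$. For such $h$ we write $h_r=r^2\,h\circ\Pi_r$ and
$$\LL h=\Delta_xh+\de_y^2h+\frac{a}{y}\de_yh.$$

\begin{lem}\label{test}
If $h$ is admissible near $\ov{\Sigma_s}$, then $|\ddbar h_r|_{\omega_0}\leq C_{h,s}$ on $S_{sr}$, and
$$\int_{S_{sr}}\big|\Delta_{g_0}h_r-(\LL h)\circ\Pi_r\big|\,d\nu_r\to0\quad\text{as }r\to\infty.$$
\end{lem}
\begin{proof}
The $x_j$ are pluriharmonic. By the chain rule, $\ddbar h_r$ is a combination with bounded coefficients of $\ddbar y^2$ and of wedge products of $\de x_j,\de y$ with their conjugates. All of these are bounded by $\omega_0$, by \eqref{model}. On $G$, up to $O(e^{-\rho/5})$, \eqref{close} shows that $\nabla x_j,\nabla y$ are orthonormal and that $\Delta_{g_0}y^2=\frac{4(q+1)}{q+2}=\LL y^2$. So the integrand is $O(e^{-\rho/5})$ on $G$. It is bounded elsewhere, and Lemma \ref{bad} applies.
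\end{proof}

In the next two lemmas $r$ runs through a sequence tending to infinity.

\begin{lem}\label{rellich}
Let $0<s\leq\infty$, and let $v_r$ be uniformly bounded, locally Lipschitz functions on $S_{sr}$. Suppose that for each compact $O\subset\Sigma_s\cap\{y>0\}$,
$$\limsup_{r\to\infty}\int_{\Pi_r^{-1}(O)}r^2|\nabla v_r|^2_{g_0}\,d\mu_r<\infty.$$
Then, along a subsequence, there is a bounded Borel function $v$ on $\Sigma_s$ such that $v_r-v\circ\Pi_r\to0$ in $L^1(S_{s'r},\mu_r)$ for all $s'<s$. If also $(r|\nabla v_r|_{g_0}-1)_+\to 0$ in $L^1(\Pi_r^{-1}(O),\mu_r)$ for all $O$, then $v$ can be taken to be $1$-Lipschitz.
\end{lem}
\begin{proof}
Since $\gamma<2$, the set $\Pi_r^{-1}(O)$ lies in $G$ for $r$ large. In a chart from Lemma \ref{generic}(3), regard $v_r$ as a function of $(x/r,y/r,\vartheta,w)$. It is locally bounded in $W^{1,2}$, and its derivatives in $(\vartheta,w)$ tend to zero in $L^2$, because $y^{1/(q+2)}=o(r)$. By Rellich's Theorem a subsequence converges in $L^2$ to a function $v$ of the first $k$ variables. The limits in overlapping charts agree, and $Y$ is connected, so $v$ does not depend on the chart. The convergence extends up to $y=0$ because the functions are bounded and $(\Pi_r)_*\mu_r\to\mm$. Under the last assumption $|\nabla v|\leq1$ a.e., since $\de_{x_j},\de_y$ are almost orthonormal. As $\Sigma_s$ is convex, $v$ is then $1$-Lipschitz.
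\end{proof}

\begin{lem}\label{eigen}
Let $u_r$ be smooth and strictly psh on $S_r$, with $\sup|u_r-\Phi|=o(r^2)$ and with densities converging uniformly to $1$. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\ddbar u_r$ with respect to $\omega_0$. Then for every $s<1$ and $I\subset\{1,\dots,n\}$,
$$\int_{S_{sr}}\Big|\prod_{l\in I}\lambda_l-1\Big|\,d\nu_r\to0.$$
\end{lem}
\begin{proof}
Let $e_j=(\ddbar u_r)^j\wedge\omega_0^{n-j}/\omega_0^n$. Take an admissible $\eta\geq0$ with compact support in $\Sigma_1$, and write $\eta$ also for $\eta\circ\Pi_r$. By Stokes' Theorem and Lemma \ref{test},
$$\Big|\int\eta\,(e_j-e_{j-1})\,d\nu_r\Big|\leq Cr^{-2}\sup|u_r-\Phi|\int_{\mathrm{supp}\,\eta}e_{j-1}\,d\nu_r.$$
By induction on $j$, we get $\int\eta(e_j-1)\,d\nu_r\to0$ for all such $\eta$.

By \eqref{L1}, $e_n\to1$ uniformly outside a set of $\nu_r$-measure $o(1)$. On the complement of this set, the nonnegative function
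$$\sum_l(\lambda_l-1-\log\lambda_l)=n(e_1-1)-\log e_n$$
therefore has integral $o(1)$ against $\eta\nu_r$. Hence each $\lambda_l$ tends to $1$ in measure on $S_{sr}$. The $e_j$ are nonnegative, tend to $1$ in measure, and their integrals against $\eta$ converge, so $e_j\to1$ in $L^1$. Since $\prod_{l\in I}\lambda_l\leq Ce_{|I|}$, these products are uniformly integrable, and they converge in $L^1$ as well.
\end{proof}

\section{A scale-invariant maximum principle}\label{sectmax}
\subsection{Integrability of psh functions}
The following lemma is a local counterpart of the uniform Skoda inequality for Calabi-Yau degenerations in \cite{Li2}.

\begin{lem}\label{skoda}
There is $K_0>1$ such that for every $1\leq N<\infty$, every large $r$ and every continuous psh function $u\leq0$ on $S_{K_0r}$,
$$\|u\|_{L^N(S_r,\mu_r)}\leq C_N\inf_{S_r}|u|.$$
\end{lem}
\begin{proof}
By homogeneity it suffices to assume that $u(P_0)\geq-1$ for some $P_0\in S_r$, and to bound the left side by $C_N$.

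Take $m$ large and divisible by all the $d_j$, and sections $\sigma_{k+1},\dots,\sigma_{n+1}$ of $mL$ with no common zero on $Y$. Together with $\sigma_j^{m/d_j}$, $j\leq k$, they define a finite map $X\to\mathbb{P}^n$. Dividing by $\sigma_k^{m/d_k}$, we get a finite surjective map
$$\pi=(\zeta',\zeta''):U\to(\C^*)^{k-1}\times\C^{q+1}$$
such that
\begin{equation}\label{proj}
\log|\zeta'_j|^2=m(\rho-\rho_j),\qquad\log(1+|\zeta'|^2+|\zeta''|^2)=m\rho+O(1).
\end{equation}
The maximum of $u$ over the fibers of $\pi$ is continuous and psh. Taking also the maximum over the orbits of the compact torus and of $U(q+1)$, we see that
$$M(x,s)=\max\{u(P)\ |\ x(P)=x,\ |\zeta''(P)|^2=e^{ms}\}$$
is convex in $(x,s)$ and nondecreasing in $s$.

Let $T=Cr^{2/\gamma}\gg r$ be an upper bound for $\rho$ on $S_r$. If $K_0$ is large, then $M$ is defined and nonpositive for $|x|<2r$, $|s|<3T$, and $M(x(P_0),2T)\geq-1$. By convexity, $M\geq-C$ for $|x|\leq r$, $|s|\leq2T$. Given $P\in S_r$, let $P'$ realize $M(x(P),\rho(P))$. Using \eqref{proj} we obtain
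\begin{equation}\label{nearby}
u(P')\geq-C,\qquad|\rho_j(P')-\rho_j(P)|\leq C\quad\text{for all }j.
\end{equation}

The second inequality implies that the $\omega_{\log}$-distance between $P$ and $P'$ is uniformly bounded. Indeed, any sequence of such pairs subconverges in $X$ to two points of the same open stratum $\bigcap_{j\in J}D_j\backslash\bigcup_{j\notin J}D_j$, which is connected. Cover a path between them in this stratum by finitely many coordinate polydiscs. In each of these, two points whose $\rho_j$, $j\in J$, differ by a bounded amount are at bounded distance, and the assertion follows.

A nonpositive psh function on a Euclidean ball has $L^N$ norm on the half ball bounded by a constant times the infimum of its absolute value there, see \cite[Theorem 4.4.5]{Ho}. Apply this in logarithmic coordinates, along a chain of boundedly many overlapping balls of fixed size from $P'$ to $P$. The chain stays in $S_{K_0r}$, since the $\rho_j$ are Lipschitz for $\omega_{\log}$. By \eqref{nearby}, $\int|u|^Nd\mu\leq C_N$ on an $\omega_{\log}$-ball of fixed radius around $P$. Finally, $S_r$ is covered by at most $Cr^{k+a}$ such balls.
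\end{proof}

\subsection{The maximum principle}
\begin{prop}\label{abp}
Let $r$ be large, $V\subset S_r$ open, $\alpha$ a Hermitian metric on $V$, and $b\geq0$ a continuous function on $V$. Suppose that $v\in C^2(V)\cap C^0(\ov V)$ satisfies $v\leq0$ on $\de V$ and
$$\tr_\alpha\ddbar v\geq-nb\,(\mu/\alpha^n)^{1/n}\quad\text{on }V.$$
Then
$$\sup_Vv\leq Cr^2\|b\|_{L^p(V,\mu_r)},$$
where $C$ is independent of $r,V,\alpha,b$.
\end{prop}
\begin{proof}
All norms below are taken with respect to $\mu_r$. Choose $R\in[K_0r,2K_0r]$ with $R^2$ a regular value of $\Phi$, and define $N$ by $\frac1n-\frac1p=\frac{3}{2N}$. For $s>0$ let $v_s=(v-s)_+$, which has compact support in $V$, and let $H>v_sb$ be a smooth function on $\ov{S_R}$.

A large multiple of $\Phi-R^2$ is a subsolution of the Dirichlet problem
$$(\ddbar u)^n=H^n\mu\ \text{ on }S_R,\qquad u=0\ \text{ on }\de S_R,$$
so by \cite[Theorem 1.1]{GL} there is a smooth psh solution $u\leq0$. Integrating by parts $n$ times as in \cite{Bl},
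$$\int_{S_R}|u|^n\omega_0^n\leq n!\,R^{2n}\int_{S_R}(\ddbar u)^n.$$
Since $\nu_r(S_r)\geq C^{-1}$, this gives $\inf_{S_r}|u|\leq Cr^2\|H\|_{L^n}$, and then by Lemma \ref{skoda},
\begin{equation}\label{uN}
\|u\|_{L^N(S_r)}\leq Cr^2\|H\|_{L^n}.
\end{equation}

If $\frac12v_s^2+u$ had a positive maximum, then at that point $v_s>0$, and the arithmetic-geometric mean inequality would give
$$0\geq v_s\tr_\alpha\ddbar v+\tr_\alpha\ddbar u\geq n(H-v_sb)(\mu/\alpha^n)^{1/n}>0.$$
Hence $v_s^2\leq2|u|$. Let $m(s)=\mu_r\{v>s\}$. Using \eqref{uN}, letting $H\to v_sb$ uniformly, and applying H\"older's inequality,
$$\|v_s\|_{L^{2N}}^2\leq Cr^2\|v_sb\|_{L^n}\leq Cr^2\|b\|_{L^p}\|v_s\|_{L^{2N}}\,m(s)^{1/N}.$$
It follows that for all $s,t>0$,
$$m(s+t)\leq\big(Cr^2\|b\|_{L^p}/t\big)^{2N}m(s)^2.$$
Since $m\leq C$, De Giorgi's iteration lemma gives $m(s)=0$ for $s> Cr^2\|b\|_{L^p}$.
\end{proof}

\begin{cor}\label{comp}
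Let $u_1,u_2$ be smooth and strictly psh near $\ov V$, where $V\subset S_r$ is open, with densities $f_1,f_2$. If $u_1\leq u_2$ on $\de V$, then
$$\sup_V(u_1-u_2)\leq Cr^2\big\|(f_2^{1/n}-f_1^{1/n})_+\big\|_{L^p(V,\mu_r)}.$$
\end{cor}
\begin{proof}
Take $\alpha=\ddbar u_2$, and use $\tr_\alpha\ddbar(u_1-u_2)\geq n\big((f_1/f_2)^{1/n}-1\big)$.
\end{proof}

\section{Existence of the complete metric}\label{sectexist}
In this section we prove Theorem \ref{main}. The main step is the following proposition, which carries closeness to $\Phi$ from one scale to a smaller one. Recall that affine functions of $x$ are pluriharmonic on $U$.

\begin{prop}\label{decay}
There are $\beta\in(0,\frac12)$ and $r_0,C>0$ with the following property. Let $r\geq r_0$, and let $u$ be smooth and strictly psh on $S_r$, with density $f$, such that
\begin{equation}\label{hyp}
|u-\Phi|\leq r^{2-\kappa},\qquad|f-1|\leq r^{-2\kappa}\quad\text{on }S_r.
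\end{equation}
Then there is an affine function $\ell(x)$, with $|\ell(0)|+r|\nabla\ell|\leq Cr^{2-\kappa}$, such that
$$|u-\ell-\Phi|\leq(\beta r)^{2-\kappa}\quad\text{on }S_{\beta r}.$$
\end{prop}

\subsection{Reduction of Theorem \ref{main} to Proposition \ref{decay}}
Let $R$ be large, with $R^2$ a regular value of $\Phi$, and put $\tau=R^{\delta-2}$. We consider the equation
\begin{equation}\label{cy}
(\ddbar\vp_R)^n=e^{\tau(\vp_R-\Phi)}\mu\quad\text{on }S_R.
\end{equation}

Put $\chi_R^*=-\frac{n+1}{\tau}\log(R^2-\Phi)$. Since $S_R$ is strictly pseudoconvex, $\ddbar\chi^*_R$ is complete with bounded geometry, and $e^{\tau(\chi_R^*-\Phi)}\mu/(\ddbar\chi_R^*)^n$ is smooth and positive up to $\de S_R$. By Cheng-Yau \cite[Theorem 4.4]{CY}, equation \eqref{cy} therefore has a smooth solution such that $\vp_R-\chi^*_R$ is bounded and $\omega_R=\ddbar\vp_R$ is uniformly equivalent to $\ddbar\chi_R^*$, with constants depending on $R$. In particular $\omega_R$ is complete on each component of $S_R$, and
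\begin{equation}\label{ric}
\Ric(\omega_R)=-\tau\omega_R+\tau\omega_0\geq-\tau\omega_R.
\end{equation}

\medskip
{\bf Claim 1.} We have $\vp_R\geq\Phi-CR^{2-2\delta}$ on $S_R$, and $\vp_R\leq\Phi+CR^{2-2\delta}\log R$ on $S_{R/4}$.
\medskip

On $\{\vp_R<\Phi\}\Subset S_R$ the density of $\vp_R$ is at most $1$, so the lower bound follows from Corollary \ref{comp} and \eqref{Lp}.

For the upper bound, first let $t=1-2\Phi/R^2$, and consider $\psi=\Phi-\frac{n+1}{\tau}\log t$ on $\{t>0\}$. Since $|\de\Phi|^2_{\omega_0}\leq C\Phi$ and $\tau R^2\geq1$, the density of $\psi$ is at most
$$Ct^{-n-1}F\leq CR^{2n}e^{\tau(\psi-\Phi)}.$$
At a maximum of $\vp_R-\psi$ we thus get $\tau(\vp_R-\psi)\leq C\log R$. Hence
$$\vp_R\leq\Phi+\ve R^2\quad\text{on }\ov{S_{R/2}},\qquad\text{where }\ve=CR^{-\delta}\log R.$$

To improve this, fix an admissible $0\leq\eta\leq1$ which vanishes on $\Sigma_{1/4}$ and equals $1$ outside $\Sigma_{1/3}$. By Lemma \ref{test} there is $C_1$ such that
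$$\psi'=\Phi+\ve\eta_R+C_1\ve/\tau$$
is strictly psh with density at most $e^{C_1\ve}F$. On $\{\vp_R>\psi'\}\cap S_{R/2}\Subset S_{R/2}$, the density of $\vp_R$ is at least $e^{C_1\ve}$ by \eqref{cy}. Corollary \ref{comp} and \eqref{Lp} give $\vp_R\leq\psi'+CR^{2-2\delta}$ on $S_{R/2}$. Since $\ve/\tau=CR^{2-2\delta}\log R$, Claim 1 follows.

\medskip
{\bf Claim 2.} There is an affine function $\ell_R(x)$ such that $u_R=\vp_R-\ell_R$ satisfies
\begin{equation}\label{uR}
|u_R-\Phi|\leq C\Phi^{1-\kappa/2}\ \text{ on }S_{R/4},\qquad u_R\geq\tfrac12\Phi-C\ \text{ on }S_R.
\end{equation}

By Claim 1,
\begin{equation}\label{rhs}
\tau|\vp_R-\Phi|\leq CR^{-\delta}\log R\quad\text{on }S_{R/4},
\end{equation}
and $\vp_R$ satisfies \eqref{hyp} with $r=R/4$. Let $r_j=\beta^jR/4$, and let $J$ be the first index with $r_J<r_0$. The condition on the density persists when $r$ decreases. So Proposition \ref{decay} can be applied repeatedly, and gives affine functions $\ell_0,\dots,\ell_{J-1}$ with
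$$|\vp_R-\ell_0-\dots-\ell_{j-1}-\Phi|\leq r_j^{2-\kappa}\quad\text{on }S_{r_j},\qquad 0\leq j\leq J.$$
Let $\ell_R$ be their sum. Since $\kappa<1$, on $S_{r_j}$ we have
$$|\ell_j+\dots+\ell_{J-1}|\leq C\sum_{l\geq j}\big(r_l^{2-\kappa}+r_l^{1-\kappa}r_j\big)\leq Cr_j^{2-\kappa}.$$
Thus $|u_R-\Phi|\leq Cr_j^{2-\kappa}$ on $S_{r_j}$ for all $j\leq J$, which gives the first bound in \eqref{uR}, and the second one on $S_{R/4}$. In the same way $|\ell_R|\leq CR^{2-\kappa}$ on $S_R$. Together with Claim 1, this gives $u_R\geq\Phi/2$ outside $S_{R/4}$.

\medskip
{\bf Claim 3.} Along a sequence $R\to\infty$, the functions $u_R$ converge locally smoothly to a strictly psh function $\vp$ on $U$ which satisfies $(\ddbar\vp)^n=\mu$ and \eqref{growth}.
\medskip

Let $B\geq0$ bound the bisectional curvature of $\theta$ on $X$ from above. By \eqref{ric} and the Chern-Lu inequality, the function
$$Q=\log\tr_{\omega_R}\theta+(B+1)\rho-u_R$$
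satisfies $\tr_{\omega_R}\ddbar Q\geq\tr_{\omega_R}\theta-n-1$. It tends to $-\infty$ at $\de S_R$, so it has a maximum, where $\tr_{\omega_R}\theta\leq n+1$. Since $\gamma>1$, \eqref{uR} gives $(B+1)\rho-u_R\leq C$. Hence $Q\leq C$, and so $\tr_{\omega_R}\theta\leq Ce^{u_R}$.

Together with \eqref{cy}, \eqref{uR} and \eqref{rhs}, this shows that on every compact subset of $U$ the functions $u_R$ are uniformly bounded and the metrics $\omega_R$ are uniformly equivalent to $\theta$. The pluriharmonic functions $\tau\ell_R$ tend to zero locally uniformly by \eqref{uR} and \eqref{rhs}, hence locally smoothly. The complex Evans-Krylov estimate \cite{Wa} and Schauder theory, applied to \eqref{cy}, now give Claim 3.

\medskip
{\bf Claim 4.} The distance function of $\omega=\ddbar\vp$ satisfies
\begin{equation}\label{harnack}
\Phi(P')\leq C\big(\Phi(P)+d(P,P')^2\big)\quad\text{for all }P,P'\in U.
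\end{equation}

This is our first smearing argument, in which the auxiliary function is the potential itself. We carry it out for the metrics $\omega_R$, which are known to be complete. By \eqref{uR} there is a uniform $C_0$ with $u_R+C_0\geq\Phi/2$, and the Riemannian Laplacian of $u_R$ equals $2n$. So $v(\cdot,s)=u_R+C_0+2ns$ is a positive solution of the heat equation of $\omega_R$. By \eqref{ric}, the Li-Yau Harnack inequality \cite[Theorem 2.2]{LY} gives
$$v(P',s)\leq C\,v(P,2s)\exp\big(Cd_{\omega_R}(P,P')^2/s+C\tau s\big),$$
with $C$ depending only on $n$. Take $s=d(P,P')^2+1$. By Claim 3, for $R$ large in our sequence we have $d_{\omega_R}(P,P')^2\leq s$ and $\tau s\leq1$. Now \eqref{harnack} follows from \eqref{uR}, since $\Phi$ is bounded away from zero.

As $\Phi$ is proper, \eqref{harnack} shows that bounded subsets of $(U,d)$ are relatively compact. Hence $\omega$ is complete, and it only remains to prove Proposition \ref{decay}.

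\subsection{Proof of Proposition \ref{decay}}
We first need an interior estimate for the linearized equation.

\begin{lem}\label{linear}
Let $v$ be a measurable function on $\Sigma_1$ with $|v|\leq1$, such that $\int v\,\LL\eta\,d\mm=0$ for all admissible $\eta$ with compact support in $\Sigma_1$. Then $v$ agrees a.e.\ with an admissible function. Moreover, there is an affine function $\ell(x)$, with coefficients bounded by $C_2$, such that $|v-\ell|\leq C_2s^2$ on $\Sigma_s$ for all $s\leq\frac12$. Here $C_2$ depends only on $n$ and $k$.
\end{lem}
\begin{proof}
In the variable $t=y^2$ we have $\LL=\Delta_x+4t\de_t^2+\frac4\gamma\de_t$, and $\mm$ is a multiple of $t^{1/\gamma-1}dx\,dt$. Mollify $v$ in $x$. This preserves the equation on a slightly smaller domain and makes all $x$-derivatives bounded. For fixed $x$, the equation then says that
$$4t^{1/\gamma}\de_tv+\int_0^t s^{1/\gamma-1}\Delta_xv(x,s)\,ds$$
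is constant in $t$. Testing with a function equal to $1$ near $t=0$ shows that the constant is zero. Thus
\begin{equation}\label{ode}
\de_tv(x,t)=-\frac14\int_0^1s^{1/\gamma-1}\Delta_xv(x,st)\,ds.
\end{equation}
By induction, $v$ is smooth in $(x,t)$, and all its derivatives are controlled by its $x$-derivatives.

To bound the latter independently of the mollification, let $v_j=\de_{x_j}v$ and let $\eta$ be an admissible cutoff function. Then $\LL(\eta^2v_j^2)\geq-Cv_j^2$ and $\LL v^2\geq2v_j^2$, so $\LL(\eta^2v_j^2+Cv^2)\geq0$. The maximum principle holds up to $t=0$: we have $\LL t>0$, while $\LL h=\Delta_xh+\frac4\gamma\de_th\leq0$ at a maximum of $h$ on $\{t=0\}$. Hence $|v_j|\leq C$ in the interior.

Since $v_j$ is again a solution, all $x$-derivatives are bounded in the interior, and by \eqref{ode} so are all derivatives. We can now remove the mollification, and take $\ell=v(0)+\nabla_xv(0)\cdot x$.
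\end{proof}

Fix $\beta<\frac12$ with $2C_2\beta^2\leq\beta^{2-\kappa}$. It suffices to show that, given a sequence $r\to\infty$ and functions $u$ satisfying \eqref{hyp}, the conclusion of Proposition \ref{decay} holds for large $r$ along a subsequence, with a constant depending only on $C_2$. Put
$$\ve=r^{-\kappa},\qquad v_r=\frac{u-\Phi}{\ve r^2},\qquad\omega_u=\ddbar u,$$
so that $|v_r|\leq1$. By \eqref{L1}, \eqref{Lp} and \eqref{hyp},
\begin{equation}\label{small}
\|f-F\|_{L^1}+\|F^{1/n}-1\|_{L^p}+\|f-1\|_{L^\infty}=o(\ve),
\end{equation}
where the norms are on $(S_r,\mu_r)$.

Over a compact subset of $\Sigma_1\cap\{y>0\}$, Lemma \ref{generic} gives
$$\tr_{\omega_0}\omega_u\geq n(f/F)^{1/n}\geq n-o(\ve),$$
and so $r^2\Delta_{g_0}v_r\geq-o(1)$. Multiply by $1+v_r$ and by the square of a cutoff function pulled back by $\Pi_r$, and integrate by parts. This gives the energy bound required in Lemma \ref{rellich}. Passing to a subsequence, we obtain $v$ with $|v|\leq 1$ such that
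\begin{equation}\label{conv}
v_r-v\circ\Pi_r\to0\quad\text{in }L^1(S_{sr},\mu_r),\ \text{ for all }s<1.
\end{equation}

Next, let $\eta$ be admissible with compact support in $\Sigma_1$. By Stokes' Theorem,
$$\frac1\ve\int(\eta\circ\Pi_r)(f-F)\,d\mu_r=\frac{1}{r^{k+a}}\sum_{j=0}^{n-1}\int v_r\,\ddbar\eta_r\wedge\omega_u^j\wedge\omega_0^{n-1-j}.$$
The left side tends to zero by \eqref{small}. On the right side, $v_r$ and $|\ddbar\eta_r|_{\omega_0}$ are bounded. Diagonalizing $\omega_u$ and using Lemma \ref{eigen}, we can replace $\omega_u$ by $\omega_0$ at the cost of an error $o(1)$. Lemma \ref{test} and \eqref{conv} then give $\int v\,\LL\eta\,d\mm=0$. By Lemma \ref{linear}, we may take $v$ to be admissible.

We now show that the convergence in \eqref{conv} is uniform on $S_{r/2}$, including the bad region. Fix $t>0$ and an admissible $\eta\geq0$ which vanishes on $\Sigma_{1/2}$ and equals $3$ outside $\Sigma_{3/4}$. On $S_{7r/8}$ define
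$$\psi^\pm=\Phi+\ve\big(v\pm(t+\eta)\big)_r,\qquad V^\pm=\{\pm(u-\psi^\pm)>0\}.$$
By Lemma \ref{test}, $\psi^\pm$ is strictly psh with density $f^\pm=(1+O(\ve))F$. The sets $V^\pm$ are contained in $S_{3r/4}$, and $\mu_r(V^\pm)\to0$ by \eqref{conv}. Using \eqref{small},
$$\big\|(f^\pm)^{1/n}-f^{1/n}\big\|_{L^p(V^\pm,\mu_r)}\leq C\ve\,\mu_r(V^\pm)^{1/p}+o(\ve)=o(\ve).$$
Corollary \ref{comp} gives $\pm(u-\psi^\pm)\leq o(\ve r^2)$. Therefore $|v_r-v\circ\Pi_r|\leq t+o(1)$ on $S_{r/2}$, and $t$ was arbitrary.

Finally, with $\ell$ as in Lemma \ref{linear}, on $S_{\beta r}$ we have for $r$ large
$$|v_r-\ell(x/r)|\leq C_2\beta^2+o(1)\leq\beta^{2-\kappa}.$$
The affine function $r^{2-\kappa}\ell(x/r)$ thus has the required properties. This proves Proposition \ref{decay}, and with it Theorem \ref{main}.\qed

\section{The tangent cone at infinity}\label{sectcone}
In this section we prove Theorem \ref{cone}, following the scheme of \cite{LT} recalled in section \ref{idea}. Let $g$ be the complete Ricci-flat metric of Theorem \ref{main}. Take a sequence $r\to\infty$ and points $P,P'\in S_r$, with $\Pi_r(P)\to\xi$ and $\Pi_r(P')\to\xi'$. It suffices to show that, along a subsequence,
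\begin{equation}\label{goal}
d(P,P')/r\to|\xi-\xi'|.
\end{equation}

Fix $0<t<1$, and let $B,B'$ be the $g$-balls of radius $tr$ around $P,P'$. By \eqref{harnack}, they lie in $S_{K_1r}$ for a uniform $K_1$. By \eqref{growth} and Lemma \ref{eigen}, the eigenvalues $\lambda_l$ of $\omega$ with respect to $\omega_0$ satisfy
\begin{equation}\label{eig}
\int_{S_{sr}}\Big|\prod_{l\in I}\lambda_l-1\Big|\,d\nu_r\to0\quad\text{for every $I$ and every }s<\infty.
\end{equation}
Below, the constants $C$ do not depend on $t$.

\subsection{Smearing}
We first show that the given points can be replaced by sets of definite volume.

\medskip
{\bf Claim 5.} For $r$ large there is $E\subset B$ with $\mu_r(E)\geq C^{-1}t^{2p}$, on which $|\Pi_r-\xi|\leq Ct^{1/2}$. There is an analogous set $E'\subset B'$.
\medskip

By \cite[Theorem 6.33]{CC} there is a cutoff function supported in $B$, equal to $1$ at $P$, whose Laplacian is bounded by $C(tr)^{-2}$. Proposition \ref{abp} with $\alpha=\omega$ gives $1\leq Ct^{-2}\mu_r(B)^{1/p}$, that is, $\mu_r(B)\geq C^{-1}t^{2p}$.

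Write $\xi=(x_0,y_0)$. By truncating $|x-x_0|^2+(y^2-y_0^2)^2$ we obtain an admissible function $\chi$ which is constant outside a compact set, vanishes at $\xi$, and satisfies $\chi\geq C^{-1}\min(1,|\cdot-\xi|^4)$. By Lemma \ref{test}, after multiplying $\chi$ by a small constant we have $\ddbar\chi_r\leq\frac12\omega_0$ on $U$. By \eqref{growth} there is $C_t$ with $|\vp-\Phi|\leq\frac{t^2}{2}\Phi+C_t$. Our substitute for the reduced distance is
$$\bar L=\vp-\Big(1-\frac{t^2}{2}\Big)\Phi+C_t+\chi_r.$$
It satisfies $\ddbar\bar L\leq\omega$, and therefore
$$\bar L\geq\chi_r\geq0,\qquad\Delta_g\bar L\leq2n,\qquad\bar L(P)\leq t^2r^2+o(r^2).$$

Since $\bar L+2ns$ is a nonnegative supersolution of the heat equation, we have $e^{s\Delta_g}\bar L\leq\bar L+2ns$. For $s=t^2r^2$, the heat kernel centered at $P$ is at least $C^{-1}/\mathrm{Vol}(B)$ on $B$, by \cite{LY}. Hence for $r$ large,
$$\frac{1}{\mu(B)}\int_B\chi\circ\Pi_r\,d\mu\leq\frac{C}{r^2}\big(\bar L(P)+t^2r^2\big)\leq Ct^2.$$
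So $\chi\circ\Pi_r\leq2Ct^2$ on at least half of $B$. Since $\Pi_r$ is bounded on $B$, this proves Claim 5.

\subsection{The upper bound}
Let
$$v_r=\min\big(d(P,\cdot)/r,\ |\xi-\xi'|+1\big).$$
Then $r^2|\nabla v_r|^2_{g_0}\leq\max_l\lambda_l$. By \eqref{eig} and Lemma \ref{rellich}, along a subsequence there is a $1$-Lipschitz function $v$ on $\HH$ with $v_r-v\circ\Pi_r\to0$ in $L^1(S_{K_1r},\mu_r)$. By Claim 5 we can choose $Q\in E$ and $Q'\in E'$ at which this difference is $o(1)$. Since $v_r(Q)\leq t$,
$$v_r(P')\leq v_r(Q')+t\leq v_r(Q)+|\Pi_r(Q)-\Pi_r(Q')|+t+o(1)\leq|\xi-\xi'|+Ct^{1/2}+o(1).$$
Letting $t\to0$, we get
\begin{equation}\label{upper}
\limsup d(P,P')/r\leq|\xi-\xi'|.
\end{equation}

\subsection{The lower bound}
Here we must rule out shortcuts through the region where $\omega$ is much smaller than $\omega_0$. Choose a unit vector $e\in\R^k$ with $e\cdot(\xi'-\xi)=|\xi'-\xi|$, and put
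$$h=e\cdot\Pi,\qquad b=(|\nabla h|_g-1)_+.$$
Let $\lambda_1$ be the smallest eigenvalue. Since $|\nabla h|_{g_0}\leq1$ we have $b\leq(\lambda_1^{-1}-1)_+$, and so
$$b\,\mu_r=b\,\lambda_1\cdots\lambda_n\,\nu_r\leq|\lambda_2\cdots\lambda_n-\lambda_1\cdots\lambda_n|\,\nu_r.$$
By \eqref{eig}, $\int_{S_{sr}}b\,d\mu_r\to0$ for every $s$.

By \eqref{upper} and \eqref{harnack}, all minimal geodesics $\Gamma_{Q,Q'}$ from $Q\in E$ to $Q'\in E'$ have length at most $Cr$ and lie in $S_{K_2r}$, for a fixed $K_2$. The Jacobian monotonicity that we need is Bishop's, in the integrated form of the Cheeger-Colding segment inequality \cite[Theorem 2.11]{CC}:
$$\int_{E\times E'}\Big(\int_{\Gamma_{Q,Q'}}b\Big)\,d\mu_r(Q)\,d\mu_r(Q')\leq Cr\big(\mu_r(E)+\mu_r(E')\big)\int_{S_{K_2r}}b\,d\mu_r.$$
For fixed $t$ the measures of $E$ and $E'$ are bounded below, so $b$ has integral $o(r)$ along a typical such geodesic. Its endpoints then satisfy $h(Q')-h(Q)\leq d(Q,Q')+o(r)$, and Claim 5 gives
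$$|\xi-\xi'|\leq d(P,P')/r+Ct^{1/2}+o(1).$$
Letting $t\to0$ and using \eqref{upper}, we obtain \eqref{goal}.

This proves the distance estimate in Theorem \ref{cone}. Balls of radius $sr$ around a fixed point lie in $S_{Csr}$ by \eqref{harnack}. Moreover $(\Pi_r)_*\mu_r\to\mm$, and $\mm$ has full support in $\HH$. The maps $\Pi_r$ are therefore pointed measured Gromov-Hausdorff approximations from $(U,r^{-2}g,\mu_r)$ to $(\HH,|\cdot|,\mm)$, and the remaining assertions follow.\qed

\begin{rmk}
Proportionality provides the $k-1$ pluriharmonic functions $x_j$, and the assumption $k<n$ gives $a>0$, so that the bad region has vanishing relative volume. Our argument does not apply without them, and in particular it says nothing about the two exceptional cases in Corollary \ref{picard}. It also does not decide whether, for $k\geq3$, there is a further complete metric on $U$ asymptotic to the homogeneous ansatz of \cite{CTY}.
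\end{rmk}

\end{document}
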